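\documentclass[a4paper,UKenglish]{lipics-v2019}

\usepackage{amsmath,amssymb}
\usepackage{paralist}

\newcommand{\Nats}{\mathbb{N}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\full}{\mathrm{full}}

\title{Deciding Domination for Cost Automata on Infinite Trees}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Automata over infinite objects}
\keywords{cost automata, infinite trees, boundedness, finite-memory strategies}
\nolinenumbers
\hideLIPIcs

\begin{document}

\maketitle

\begin{abstract}
  The domination problem is shown to be decidable for alternating cost
  automata on infinite trees, with any number of counters and any parity
  condition. This includes the boundedness problem for distance-parity
  automata, left open by Colcombet and L\"oding (2008). Earlier algorithms
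  restricted the acceptance condition, the counters, or the trees.
  The finite-memory conjecture, which was the expected route to such a
  result, is also settled for games on trees. The player who maximises the
  cost needs only an amount of memory that is independent of the cost, but
  the player who minimises it may need more. Indeed, an alternating
  automaton with two states and one counter is equivalent to no
  non-deterministic $B$-parity automaton, so the latter automata do not
  capture cost monadic logic on infinite trees.
\end{abstract}

\section{Introduction}

Many questions in automata theory ask whether some resource can be bounded
uniformly over all inputs. Cost automata are a common language for such
questions. They have counters that can be incremented and reset, and the
cost of an input is the least bound on the counters under which it is
accepted. The \emph{boundedness} problem asks whether all inputs have cost
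below a common bound. The more general \emph{domination} problem asks, for
two automata, whether the second is bounded on every set of inputs on which
the first is. The theory grew out of work on star height by
Hashiguchi~\cite{Has82} and Kirsten~\cite{Kir05}, and domination is known to
be decidable on finite words~\cite{Col09}, finite trees~\cite{CL10}, and
infinite words (see~\cite{KVB12}).

On infinite trees the counters are combined with a parity condition, and
even boundedness for non-deterministic automata has been open. Colcombet and
L\"oding~\cite{CL08} raised this problem in their work on the Mostowski
hierarchy; see also the account in~\cite{BCPS19}. The known positive results
are of three kinds. Some restrict the acceptance condition, notably to weak
and quasi-weak automata~\cite{VB11,KVB11,BCKPV14}. Others allow any parity
condition but only a counter that is never reset~\cite{BOW14,BCCV15}. The
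third kind restricts the input to trees with countably many
branches~\cite{FHKS15}.

The obstacle is the memory needed to play acceptance games. A strategy can
be written on the input tree, and then checked by an automaton, if its
memory does not grow with the cost. Colcombet and L\"oding conjectured that
such strategies exist once the bound is allowed to deteriorate. Fijalkow,
Horn, Kuperberg, and Skrzypczak~\cite{FHKS15} refuted the conjecture on
arbitrary arenas and proved it for arenas over trees with countably many
branches. They left open the case that tree automata require: the arena has
boundedly many positions over each node of the full binary tree, and the
memory may depend on this \emph{width}.

Our main result is that domination is decidable for alternating cost
automata on infinite trees, with no restriction on counters or priorities
(Theorem~\ref{thm:main}). We also settle the remaining case of the
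finite-memory conjecture, and the answer depends on the player. It is
positive for the player who maximises the cost (Theorem~\ref{thm:memory}),
which turns out to be enough for decidability. It is negative for the player
who minimises the cost, and the failure is not particular to one method of
proof: alternating cost automata cannot be made non-deterministic at all
(Theorem~\ref{thm:no}). As a consequence, Rabin's correspondence between
logic and non-deterministic automata does not extend to cost monadic logic
and $B$-parity automata. We do not settle the decidability of that logic.

The idea behind the positive result comes from the translation of
alternating parity word automata to weak automata by Daviaud, Jurdzi\'nski,
and Lehtinen~\cite{DJL19}, which builds on work of Klarlund~\cite{Kla91} and
of Kupferman and Vardi~\cite{KV01}. A progress measure on an infinite run
dag may need infinitely many values. They decompose the dag hierarchically,
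so that every persistent part uses up some of the width, while the remaining
parts are left after a finite but unbounded time. The labels then fit in a
finite tree that depends only on the width and the number of priorities.

Their decomposition looks at the whole future of a single word, and on a
tree different branches would ask for different decompositions. We replace
it by one that is chosen from the root downwards. At every node we pick an
ordinal, the \emph{pivot}, which separates the positions of low rank from
those of high rank in such a way that both parts are narrower than the
arena. The pivot may change infinitely often along a branch, but it changes
only finitely often along any play. Recursion on the two parts gives a
finite hierarchy of memory states which, like the universal tree
in~\cite{DJL19}, serves all arenas of a given width at once.

The remaining ingredients have precedents too. Replacing a bound by an
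$\omega$-regular condition in a finite game is the method
of~\cite{CL10,Boj15,CF16}. Games in which one player builds a tree while the
other selects threads to follow were used by Skrzypczak and
Walukiewicz~\cite{SW16} and by Niwi\'nski, Parys, and
Skrzypczak~\cite{NPS26}; the marking of one predecessor for each thread is
borrowed from the latter. The nested budgets in our counterexample are in
the spirit of the arenas of~\cite{FHKS15}.

\section{Cost automata}

A \emph{tree} over a finite alphabet $\Sigma$ is a map
$t : \{0,1\}^* \to \Sigma$. An \emph{alternating $B$-parity automaton}, or
\emph{cost automaton}, has a finite set $Q$ of states, an initial state
$q_0$, finitely many counters, and finitely many priorities in $\Nats$. A
\emph{colour} consists of a priority and, for each counter, one of the
actions increment, reset, and skip. The transition function assigns to every
state $q$ and letter $a$ a positive Boolean formula $\delta(q,a)$ whose
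\emph{atoms} are triples $(i,c,q')$ of a direction $i \in \{0,1\}$, a colour,
and a state. Boolean constants are not needed, since sink states can replace
them. The automaton is \emph{non-deterministic} if each $\delta(q,a)$ is a
disjunction of formulas of the form $(0,c,q') \wedge (1,c',q'')$.

The \emph{acceptance game} on $t$ is played by Min and Max, from the root
and the state $q_0$. At node $v$ in state $q$ they select an atom $(i,c,q')$
of $\delta(q,t(v))$, with Min resolving disjunctions and Max resolving
conjunctions. The colour $c$ is output and the play continues at $vi$ in
state $q'$. Counters start at $0$. The \emph{cost} of a play is $\infty$ if
the largest priority seen infinitely often is odd, and otherwise it is the
supremum of the counter values. The automaton \emph{computes} the function
that maps $t$ to the least $n \in \Nats$ such that Min can ensure cost at
most $n$, or to $\infty$ if there is no such $n$.

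For fixed $n$, recording the counter values in the state gives an ordinary
alternating parity automaton, whose games are positionally
determined~\cite{EJ91}. In particular, replacing transition formulas by
equivalent ones does not change the function. Except in
Section~\ref{sec:no}, we write them in conjunctive normal form and call the
clauses \emph{moves}: Max picks a move, and Min picks an atom in it.

A function $f$ \emph{dominates} a function $g$ if for every $n \in \Nats$
there is $m \in \Nats$ such that $f(t) \le n$ implies $g(t) \le m$ for all
trees $t$. Two functions, or automata, are \emph{equivalent} if each
dominates the other. Boundedness of $g$ on a regular language $L$ is the
special case in which $f$ is $0$ on $L$ and $\infty$ elsewhere.

We use the following classical results. Properties of infinite words that
are definable in monadic second-order logic (MSO) are $\omega$-regular, that
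is, recognised by deterministic parity automata. In a game on a finite graph
with an $\omega$-regular winning condition, one of the players has a
finite-memory winning strategy~\cite{BL69}. On trees of any fixed finite
arity, alternating automata with $\omega$-regular conditions effectively
recognise regular languages. Finally, emptiness of regular tree languages is
decidable, and each non-empty one contains the unfolding of a finite
graph~\cite{Rab69,Rab72}. See~\cite{GTW02} for all of these.

\section{From counters to ordered conditions}

It is convenient to place counter actions and priorities on a single scale.
An \emph{ordered condition} of \emph{height} $h$ has \emph{levels}
$1,\dots,h$, each of which is declared \emph{accepting}, \emph{rejecting},
or \emph{counted}. The \emph{dominant} level of an infinite sequence of
levels is the largest one that occurs infinitely often. For $n \ge 1$, an
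\emph{$n$-burst} is an infix in which some counted level occurs at least $n$
times and no higher level occurs. By convention every sequence has a
$0$-burst. The cost of an infinite sequence is $\infty$ if its dominant
level is not accepting, and otherwise it is the supremum of the $n$ for
which it has an $n$-burst. An \emph{ordered automaton} is defined like a
cost automaton, with levels as colours and with this notion of cost.

The next lemma is a variant of the known reduction to hierarchical counters
by appearance records~\cite{CL10,CF16}.

\begin{lemma}
\label{lem:ordered}
  Every cost automaton can be effectively translated to an equivalent
  ordered automaton.
\end{lemma}

\begin{proof}
  We take the product with a deterministic transducer from colours to
  levels. Strategies carry over in both directions, so it suffices to bound
  the costs of the input and the output of the transducer in terms of each
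  other.

  Suppose there are $k \ge 1$ counters. The transducer keeps them in places
  $1,\dots,k$. At each step it computes the largest number $\lambda$ among
  the following: $0$; the numbers $2i$ such that the counter in place $i$ is
  reset; and the numbers $2i-1$ such that the counter in place $i$ is
  incremented. It then moves the counters just reset to the lowest places,
  keeping the others in order. If $\lambda$ is odd, it outputs the counted
  level $(\lambda,0)$. If $\lambda$ is even, it outputs $(\lambda,p)$, where
  $p$ is the largest priority read since the previous step with the same
  $\lambda$ (or since the start), the current step included. This level is
  accepting if $p$ is even and rejecting otherwise. Levels are ordered
  lexicographically.

  During an $n$-burst with $\lambda = 2i-1$, no counter in a place $\ge i$
  is reset. So the counter in place $i$ stays there and reaches a value of
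  at least $n$.

  Conversely, suppose that there is no $(n+1)$-burst, and consider an
  interval in which some counter is not reset. This counter never moves
  down, and it moves up whenever a counter above it is reset. Removing the
  fewer than $k$ steps at which it moves leaves at most $k$ intervals. In
  each of them the counter has a fixed place $i$, all values
  $\lambda \ge 2i-1$ are odd, and each increment of the counter produces
  such a value. There are fewer than $(n+1)^k$ such values in the interval:
  the largest occurs at most $n$ times, and we recurse on the at most $n+1$
  pieces that it delimits. Hence the counter stays below $k(n+1)^k$.

  Finally, if the largest $\lambda$ that occurs infinitely often is odd,
  then both costs are infinite. If it is even, then the dominant level is
  $(\lambda,p)$, where $p$ is the largest priority that occurs infinitely
  often.
\end{proof}

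\section{Finite memory from bounded width}

Fix an ordered condition of height $h$. A \emph{tree arena} $\Gg$ has
pairwise disjoint finite sets $P_v$ of \emph{positions}, one for each node
$v$, and its \emph{width} is $\sup_v |P_v|$. Each position in $P_v$ has a
finite, possibly empty, set of \emph{moves}, and a move is a finite
non-empty set of \emph{edges}. An edge either is an \emph{exit}, or has a
level and a target in $P_{v0} \cup P_{v1}$. At each position Max either
\emph{stops} the play or picks a move, from which Min picks an edge. Taking
an exit ends the play.

A strategy of Max is \emph{$n$-good} from a position if, among the plays
from that position that are consistent with it,
\begin{compactitem}
\item no infinite play has an accepting dominant level, and
\item every play that Max stops has an $n$-burst.
\end{compactitem}
Nothing is required of plays that take an exit. We write $W_n(\Gg)$ for the
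set of positions from which Max has an $n$-good strategy. These sets
decrease with $n$, and $W_0(\Gg)$ contains all positions. Turning edges into
exits can only enlarge them.

The acceptance game of an ordered automaton on $t$ is a tree arena of width
$|Q|$ without exits. If the automaton computes $g$, then
\begin{equation}
\label{eq:good}
  g(t) \ge n \quad\text{if and only if}\quad
  \text{the initial position is in } W_n .
\end{equation}
Indeed, if $g(t) \ge n$ then by determinacy Max can ensure cost at least
$n$, and stopping at the first $n$-burst makes his strategy $n$-good.
Conversely, he can follow an $n$-good strategy and play arbitrarily once it
stops.

A strategy with \emph{memory $M$} is given by a table. For each position and
each memory value in $\{1,\dots,M\}$, the table either says to stop, or gives
a move and a new memory value for each edge of that move. Each position also
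has a starting memory value. The entries at different nodes need not be
related in any way.

\begin{theorem}
\label{thm:memory}
  Let $\Gg$ be a tree arena of height $h$ and width at most $w$, let
  $n \ge 1$, and let $N = (4n)^{h+w}$. Then Max has a strategy with memory
  $5^{h+w}$ that is $n$-good from every position in $W_N(\Gg)$.
\end{theorem}

The proof uses two operations on arenas. For a set $D$ of positions,
$\Gg|D$ keeps the positions in $D$, and those of their moves in which all
targets lie in $D$. For a set $Z$ of positions, $\Gg[Z]$ is obtained by
deleting every move that has a level-$h$ edge with target outside $Z$, and
turning the remaining level-$h$ edges into exits. The arena $\Gg[Z]$ has
height $h-1$, and $W_n(\Gg[Z])$ grows with $Z$.

\begin{lemma}
\label{lem:slack}
  Let $K \ge 1$ and $j \ge 0$.
  \begin{compactenum}[(a)]
  \item $W_{j+K}(\Gg) \subseteq W_K\big(\Gg|W_j(\Gg)\big)$.
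  \item Suppose that level $h$ is not counted, that $\sigma$ is $K$-good
    from $x$, and that $x \notin W_K(\Gg[Z])$. Then some finite play from
    $x$ consistent with $\sigma$ ends with a level-$h$ edge to a position
    outside $Z$, from which the continuation of $\sigma$ is $K$-good.
  \end{compactenum}
\end{lemma}

\begin{proof}
  (a) Follow a $(j+K)$-good strategy $\sigma$ and stop at the first
  $K$-burst. This is $K$-good. Whenever it plays a move, the history extended
  by any edge of that move has no $(K+1)$-burst. If $\sigma$ stops later,
  then at least $j$ of the occurrences in its $(j+K)$-burst come after this
  edge. So the continuation of $\sigma$ is $j$-good, and the target of the
  edge is in $W_j(\Gg)$.

  (b) Follow $\sigma$ and stop at the first $K$-burst. If all moves played
  up to the first level-$h$ edge survived in $\Gg[Z]$, this would be a
  $K$-good strategy there. So some history without a $K$-burst can be
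  extended by a level-$h$ edge to a position outside $Z$. No $K$-burst
  contains this edge, so the continuation of $\sigma$ is $K$-good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:memory}]
  We use induction on $h+w$. If $w=0$ there are no positions. If $h=0$ then
  all edges are exits, and Max plays any available move. Otherwise put
  $K = (4n)^{h+w-1}$ and $M = 5^{h+w-1}$. In every arena that has height
  $h-1$ and width at most $w$, or height $h$ and width at most $w-1$, the
  inductive hypothesis gives a strategy with memory $M$ that is $n$-good
  from all of $W_K$. To \emph{launch} such an arena at a position of its set
  $W_K$ means to start following this strategy there. An edge of $\Gg$ that
  is an exit only in the launched arena will always be followed by a new
  launch or by a stop. Since dominant levels do not depend on prefixes, a
  play satisfies the requirements of $n$-goodness if from some launch on it
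  follows the launched strategy.

  \medskip\noindent\textbf{Case 1: level $h$ is rejecting.}
  Let $Z = W_K(\Gg)$. Lemma~\ref{lem:slack}(b) gives
  $Z \subseteq W_K(\Gg[Z])$. Max launches $\Gg[Z]$ at the start and after
  every level-$h$ edge. A play with infinitely many launches has dominant
  level $h$, which is not accepting.

  \medskip\noindent\textbf{Case 2: level $h$ is counted.}
  For $0 \le c \le n$ let $Y_c = W_{cK}(\Gg)$, and let $c(x)$ be the largest
  $c \le n$ with $x \in Y_c$. For $c<n$ let $\Gg_c$ be $\Gg|Y_c$ with all
  level-$h$ edges turned into exits. Lemma~\ref{lem:slack}(a) gives
  $Y_{c+1} \subseteq W_K(\Gg_c)$.

  To \emph{restart} at $x$, Max sets his index to $c = c(x)-1$. He stops if
  $c=-1$ and launches $\Gg_c$ otherwise. He restarts at the beginning, after
  every level-$h$ edge, and whenever he reaches a position $y$ with
  $c(y) \ge c+2$. The index at a position $x$ is thus $c(x)$ or $c(x)-1$, so
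  memory $2M$ suffices.

  As $W_N(\Gg) \subseteq Y_n$, the index starts at $n-1$. It drops by at
  most one at a level-$h$ edge, because the target is in $Y_c$, and it
  increases at every other restart. If it reaches $-1$, then the play has at
  least $n$ edges of level $h$, which form an $n$-burst. A play with
  infinitely many restarts has dominant level $h$, which is not accepting.

  \medskip\noindent\textbf{Case 3: level $h$ is accepting.}
  Now Max must ensure that level $h$ occurs only finitely often. By adding
  positions without moves, assume that $|P_v| = w$ for every $v$.

  \emph{Ranks.} For ordinals $\beta$ define
  \[
    Z_{<\beta} = \bigcup_{\gamma<\beta} Z_\gamma , \qquad
    Z_\beta = W_{4K}\big(\Gg[Z_{<\beta}]\big).
  \]
  These sets grow with $\beta$, so there is an ordinal $\kappa$ with
  $Z_\kappa = Z_{<\kappa}$. We have
  $W_N(\Gg) \subseteq W_{4K}(\Gg) \subseteq Z_{<\kappa}$. Otherwise,
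  applying Lemma~\ref{lem:slack}(b) repeatedly to a $4K$-good strategy would
  produce a consistent play with infinitely many level-$h$ edges.

  For $0 \le j \le 4$ and $\beta \le \kappa$ put
  \[
    E^j_\beta = W_{jK}\big(\Gg[Z_{<\beta}]\big), \qquad
    F_\beta = \bigcup_{\gamma<\beta} E^3_\gamma .
  \]
  These sets also grow with $\beta$, and
  $Z_{<\beta} \subseteq F_\beta \subseteq E^3_\beta \subseteq E^2_\beta
  \subseteq E^1_\beta$. By Lemma~\ref{lem:slack}(a),
  \begin{equation}
  \label{eq:middle}
    E^j_\beta \subseteq W_K(\mathcal{M}^j_\beta), \quad\text{where }
    \mathcal{M}^j_\beta = \Gg[Z_{<\beta}] \,\big|\, E^{j-1}_\beta
    \text{ and } 1 \le j \le 4 .
  \end{equation}
  Moreover,
  \begin{equation}
  \label{eq:confined}
    Z_{<\beta} \subseteq W_K(\Gg|F_\beta).
  \end{equation}
  To see this, start in $Z_\gamma = E^4_\gamma$ with $\gamma<\beta$, and
  follow a $K$-good strategy of $\mathcal{M}^4_\gamma$. The play stays in
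  $E^3_\gamma$ until a level-$h$ edge takes it to some $Z_{\gamma'}$ with
  $\gamma'<\gamma$, where we repeat. This happens only finitely often.

  \emph{Pivots.} Let $\full(v)$ be the least $\gamma<\kappa$ with
  $P_v \subseteq E^3_\gamma$, or $\kappa$ if there is none. The \emph{pivot}
  of the root $\varepsilon$ is $\beta(\varepsilon) = \full(\varepsilon)$,
  and the pivot of a child $v$ of $u$ is
  \[
    \beta(v) =
    \begin{cases}
      \full(v) & \text{if } P_v \cap E^2_{\beta(u)} = \emptyset, \\
      \min\{\beta(u), \full(v)\} & \text{otherwise.}
    \end{cases}
  \]
  The following properties hold, where $u$ denotes the parent of $v$.
  \begin{compactenum}[(P1)]
  \item $P_v \not\subseteq F_{\beta(v)}$.
  \item If $\beta(v)<\kappa$ then $P_v$ meets $E^2_{\beta(v)}$.
  \item If $\beta(v) \ne \beta(u)$ and $\beta(v)<\kappa$ then
    $P_v \subseteq E^3_{\beta(v)}$.
  \item If $P_v$ meets $E^2_{\beta(u)}$ then $\beta(v) \le \beta(u)$.
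  \end{compactenum}
  Property (P1) holds because $P_v$ is finite and $\beta(v) \le \full(v)$.
  For (P2) and (P3), note that either $\beta(v) = \full(v)$, or
  $\beta(v) = \beta(u)$ and $P_v$ meets $E^2_{\beta(u)}$. Property (P4) is
  immediate.

  For each $\beta \le \kappa$ we define two more arenas. The \emph{inner}
  arena $\mathcal{I}_\beta$ keeps the positions of $\Gg|F_\beta$ that lie at
  nodes with pivot $\beta$. The \emph{outer} arena $\mathcal{O}_\beta$ keeps
  the positions of $\Gg|F_\kappa$ that lie at nodes with pivot $\beta$ and
  are not in $E^2_\beta$. In both, edges to discarded positions become
  exits. Both have width at most $w-1$: for $\mathcal{I}_\beta$ this is
  (P1), for $\mathcal{O}_\beta$ with $\beta<\kappa$ it is (P2), and
  $\mathcal{O}_\kappa$ is empty. By~\eqref{eq:confined}, we may launch
  $\mathcal{I}_\beta$ at any of its positions in $Z_{<\beta}$, and
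  $\mathcal{O}_\beta$ at any of its positions in $Z_{<\kappa}$.

  \emph{The strategy.} At a node with pivot $\beta$, Max is following the
  strategy of one of the five arenas
  $\mathcal{O}_\beta$, $\mathcal{M}^1_\beta$, $\mathcal{M}^2_\beta$,
  $\mathcal{M}^3_\beta$, $\mathcal{I}_\beta$. The pivot is determined by the
  node, so memory $5M$ suffices. He launches according to the following
  rules, in which $\beta$ is the pivot of the current node.
  \begin{compactenum}
  \item At the start, launch $\mathcal{M}^2_\beta$ if the position is in
    $E^2_\beta$, and $\mathcal{O}_\beta$ otherwise.
  \item If the pivot has just changed, launch $\mathcal{M}^3_\beta$ if
    $\beta<\kappa$, and $\mathcal{M}^1_\kappa$ if $\beta=\kappa$.
  \item If the pivot has not changed, and an edge played in
    $\mathcal{O}_\beta$ has led to $E^2_\beta$, launch $\mathcal{M}^2_\beta$.
  \item If the pivot has not changed, and a level-$h$ edge has been played
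    in some $\mathcal{M}^j_\beta$, launch $\mathcal{I}_\beta$.
  \end{compactenum}
  These rules cover all the edges that we have turned into exits.

  Edges played in $\mathcal{M}^3_\beta$ or $\mathcal{I}_\beta$ have their
  targets (in $\Gg$) in $E^2_\beta$. Those played in $\mathcal{M}^2_\beta$
  have them in $E^1_\beta$, and those played in $\mathcal{O}_\beta$ have
  them in $F_\kappa$. All three sets are contained in $E^1_\kappa$. When the
  pivot changes to $\kappa$, the previous arena is of one of these four
  kinds, so~\eqref{eq:middle} permits the launch of $\mathcal{M}^1_\kappa$.
  The launches of $\mathcal{M}^3_\beta$ are permitted by (P3)
  and~\eqref{eq:middle}, and all the others directly by~\eqref{eq:middle}
  and~\eqref{eq:confined}.

  It remains to show that every play has finitely many launches. After the
  first change of pivot, only arenas $\mathcal{M}^1_\kappa$,
  $\mathcal{M}^3_\beta$, and $\mathcal{I}_\beta$ are used. The pivot cannot
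  increase during a step in $\mathcal{M}^1_\kappa$, because it is already
  $\kappa$. It cannot increase during a step in $\mathcal{M}^3_\beta$ or
  $\mathcal{I}_\beta$, by (P4). Being an ordinal, it therefore changes only
  finitely often along the play. While it stays constant there are at most
  three launches.
\end{proof}

A first consequence concerns \emph{cost monadic logic}~\cite{Col09,CL10},
which extends MSO by atomic formulas $|X| \le \mathsf{N}$ that may occur
only positively. A sentence defines the function that maps a tree to the
least value of $\mathsf{N}$ that makes the sentence true, or to $\infty$ if
there is none.

\begin{corollary}
\label{cor:logic}
  Every cost automaton is equivalent to a sentence of cost monadic logic.
\end{corollary}

\begin{proof}
  Take an equivalent ordered automaton, of height $h$ and with $w$ states,
  computing $g$. A strategy with memory $5^{h+w}$ is a labelling of the tree
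  by a fixed finite alphabet. Consider the statement: for every such
  strategy, either some infinite play has an accepting dominant level, or
  some stopped play has no $(\mathsf{N}+1)$-burst. The last condition says
  that $|X| \le \mathsf{N}$ for every set $X$ of occurrences of one counted
  level with no higher level between them, so this is a sentence of cost
  monadic logic. By~\eqref{eq:good} it holds if $g(t) \le \mathsf{N}$. If it
  holds, then $g(t) < (4\mathsf{N}+4)^{h+w}$ by Theorem~\ref{thm:memory}.
\end{proof}

\section{From domination to emptiness via blueprints}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
  Given two alternating $B$-parity automata on infinite trees, it is
  decidable whether the function computed by the first dominates the
  function computed by the second. In particular, equivalence and
  boundedness on a regular tree language are decidable.
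\end{theorem}

By Lemma~\ref{lem:ordered} we may assume that the two automata, $\Aa$ and
$\Bb$, are ordered. Let them compute $f$ and $g$. Domination fails exactly
when there is a family of trees on which $f$ is bounded and $g$ is not. We
shall describe such a family by a single tree of larger arity. Max's
strategies in $\Bb$ will be written on this tree, as
Theorem~\ref{thm:memory} allows. Min's strategies in $\Aa$ will not be, and
this is why we need no memory bound for her.

Let $\Bb$ have height $h$, state set $Q$, and initial state $q_0$, and put
$M = 5^{h+|Q|}$. The elements of $U = Q \times \{1,\dots,M\}$ are called
\emph{tokens}. An \emph{offer} consists of a letter $a$ and, for each token
$(q,\mu)$, a move of $\Bb$ for $q$ and $a$ together with a memory value for
each atom of that move. An atom $(i,\ell,q')$ with memory value $\mu'$ gives
an \emph{arc} of level $\ell$, in direction $i$, from $(q,\mu)$ to
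$(q',\mu')$. A \emph{reply} consists of a direction and a set of
\emph{marked} triples $(u,\ell,u')$ with pairwise distinct targets $u'$. Let
$R$ be the finite set of replies.

Consider a sequence of rounds, each consisting of an offer and a reply. At
the beginning only the token $(q_0,1)$ is \emph{live}. After each round, the
live tokens are the targets of the triples marked in that round. A reply is
\emph{legal} if each marked triple is an arc of the offer that goes in the
direction of the reply and has a live source. Marking nothing is always
legal. In a legal sequence, a \emph{live path} starts at $(q_0,1)$ in the
first round, takes in each round an arc in the direction of the reply, and
visits only live tokens. It is a \emph{marked path} if all its arcs are
marked. Every live token is the end of a marked path. An infinite legal
sequence is \emph{fair} if no infinite marked path has a counted dominant
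level.

A \emph{blueprint} labels each node of $R^*$ by an offer, so that each
branch determines a sequence of rounds. It is \emph{valid} if the following
two conditions hold.
\begin{compactenum}[(V1)]
\item On every fair legal branch, no infinite live path has an accepting
  dominant level.
\item Min wins the following game, which starts at the root in the initial
  state of $\Aa$. At a node $x$, the players select an atom $(i,\ell,q')$ of
  $\Aa$ as usual, using the letter offered at $x$. Then Max picks a legal
  reply $r$ with direction $i$, and the play continues at $xr$ in state
  $q'$. Min wins if the dominant level of the play is not counted and, in
  case the branch is fair, it is accepting.
\end{compactenum}
Legality, fairness, and the property of live paths in (V1) are MSO-definable
properties of the sequence of rounds. Thus (V1) requires an $\omega$-regular
property of all branches. Condition (V2) is acceptance by an alternating
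automaton with an $\omega$-regular condition, which keeps the set of live
tokens in its state. Valid blueprints therefore form an effectively regular
tree language, and Theorem~\ref{thm:main} follows from the next two lemmas.

\begin{lemma}
  If there is a valid blueprint, then $f$ does not dominate $g$.
\end{lemma}

\begin{proof}
  Take a valid blueprint that is the unfolding of a finite graph. The game
  in (V2) is then played on a finite graph, so Min wins it with finite
  memory. Let $n$ be the number of pairs of a position of this finite game
  and a memory state. No consistent play has an $(n+1)$-burst. Otherwise,
  two occurrences of the counted level in the burst would be produced from
  the same pair. Max could repeat the segment between them forever, making
  that level dominant.

  Fix $m \ge 2$. We construct a tree $t$ with $f(t) \le n$ and $g(t) \ge m$.
  Let $k$ be the number of counted levels of $\Bb$, and let $e(\ell)$ be the
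  number of counted levels below $\ell$. Each level acts on $z \in \Nats$ by
  \[
    z \cdot \ell = m^{e(\ell)} \left\lfloor z / m^{e(\ell)} \right\rfloor +
    \begin{cases}
      m^{e(\ell)} & \text{if $\ell$ is counted}, \\
      0 & \text{otherwise.}
    \end{cases}
  \]
  This action is monotone in $z$. The \emph{weight} of a finite sequence of
  levels is obtained by applying them in turn to $0$. We need two facts.
  \begin{compactitem}
  \item A sequence without an $m$-burst has weight less than $m^k$. Indeed,
    in base $m$ there is one digit for each counted level. Until the first
    carry, that digit counts the occurrences of its level since the last
    higher one, so a carry requires an $m$-burst.
  \item If an infinite sequence has a counted dominant level $\ell$, then
    its prefixes have unbounded weights. Indeed,
    $\lfloor z/m^{e(\ell)} \rfloor$ eventually never decreases, and it
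    increases at each occurrence of $\ell$.
  \end{compactitem}

  By induction on $v \in \{0,1\}^*$ we choose a legal sequence of replies
  $x_v \in R^*$ with directions $v$, and a number $z_v(u) < m^k$ for each
  token $u$ that is live after it. Let $x_\varepsilon$ be empty and
  $z_\varepsilon(q_0,1) = 0$. Given $v$, a direction $i$, and a token $u'$,
  minimise $z_v(u) \cdot \ell$ over the arcs $(u,\ell,u')$ offered at $x_v$
  that have direction $i$ and a live source. If the minimum exists and is
  less than $m^k$, mark one arc that attains it, and let $z_{vi}(u')$ be the
  minimum. These marks form the reply that extends $x_v$ to $x_{vi}$. Let
  $t(v)$ be the letter offered at $x_v$.

  A marked path that ends in $u$ at $v$ has weight $z_v(u) < m^k$. By the
  second fact, every branch of $t$ corresponds to a fair branch of the
  blueprint. Min's strategy, played against the replies just chosen,
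  therefore shows that $f(t) \le n$.

  In the game of $\Bb$ on $t$, let Max follow the offers as long as the
  current token is live, and stop when it is not. By (V1), no infinite play
  has an accepting dominant level. By induction on length, using
  monotonicity and the first fact, a play without an $m$-burst that reaches
  $v$ ends in a live token $u$, and its weight is at least $z_v(u)$. So
  every stopped play has an $m$-burst, and $g(t) \ge m$ by~\eqref{eq:good}.
\end{proof}

\begin{lemma}
  If $f$ does not dominate $g$, then there is a valid blueprint.
\end{lemma}

\begin{proof}
  Fix $n$ such that $g$ has no finite bound on the trees with $f(t) \le n$.
  Take a deterministic finite automaton, the \emph{monitor}, that reads
  levels of $\Aa$ and enters a sink on the first $(n+1)$-burst. A
  \emph{plan} selects an atom from the move for each triple of a state of
  $\Aa$, a state of the monitor, and a move of $\Aa$. If $f(t) \le n$, then
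  positional determinacy of the product with the monitor gives Min a
  strategy that ensures cost at most $n$ and is described by one plan at
  each node.

  Consider the following game between Builder and Marker. In each round
  Builder plays an offer and a plan, and Marker plays a legal reply. A
  \emph{planned play} is a finite or infinite play of $\Aa$ that reads
  Builder's letters, goes in Marker's directions, and in which Min follows
  the plans. Builder wins if both of the following hold.
  \begin{compactenum}[(B1)]
  \item No planned play has an $(n+1)$-burst.
  \item If the sequence of rounds is fair, then every infinite planned play
    has an accepting dominant level, and no infinite live path does.
  \end{compactenum}
  This is a game on a finite graph with an $\omega$-regular condition. The
  offers of a winning strategy for Builder form a valid blueprint: (V1) is
  part of (B2), and Min wins the game in (V2) by following the plans. So it
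  suffices to defeat every finite-memory strategy of Marker.

  Fix such a strategy. The \emph{configuration} before a round consists of
  Marker's memory state, the set of live tokens, and the set of pairs (state
  of $\Aa$, state of the monitor) reached by planned plays. Let $s$ be the
  number of configurations, and put $m = s|U|+1$. Choose $t$ with
  $f(t) \le n$ and $g(t) \ge (4m)^{h+|Q|}$. By~\eqref{eq:good} and
  Theorem~\ref{thm:memory}, Max has an $m$-good strategy $\sigma$ with
  memory $M$ in the game of $\Bb$ on $t$. We may assume that its starting
  memory value is $1$.

  Builder walks down $t$ in the directions chosen by Marker. At each node he
  plays the letter of $t$, the plan of a strategy of Min that ensures cost
  at most $n$, and the table entries of $\sigma$, with arbitrary moves in
  place of stops. Then (B1) holds, and all infinite planned plays have
  accepting dominant levels.

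  Suppose first that no marked path ever has an $m$-burst. By induction on
  the rounds, every live token is reached by a play of $\sigma$ without an
  $m$-burst, namely its marked path, and so $\sigma$ does not stop there.
  Hence all live paths are plays of $\sigma$, and Builder wins.

  Suppose instead that some marked path has an $m$-burst, with counted level
  $\ell$. Two of the arcs of level $\ell$ in the burst start in the same
  token and in the same configuration, say in rounds $r<r'$. From round $r'$
  on, let Builder repeat his choices of rounds $r,\dots,r'-1$ forever. The
  replies and the configurations then repeat too. The monitor never reaches
  its sink, so (B1) holds. There is an infinite marked path with dominant
  level $\ell$, so the sequence is not fair. Builder wins again.
\end{proof}

\section{Alternation cannot be removed}
\label{sec:no}

We now show that Theorem~\ref{thm:memory} has no counterpart for Min.

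\begin{theorem}
\label{thm:no}
  There is a cost automaton with two states, one counter, and priorities $0$
  and $1$, whose function $f$ has the following properties.
  \begin{compactenum}[(a)]
  \item No non-deterministic $B$-parity automaton computes a function
    equivalent to $f$.
  \item There are no $M \in \Nats$ and $\alpha : \Nats \to \Nats$ such that,
    whenever $f(t) \le K$, Min can ensure cost at most $\alpha(K)$ on $t$ by
    a strategy with memory $M$.
  \end{compactenum}
\end{theorem}

As before, the table of a strategy may depend arbitrarily on the node. By
(a) and Corollary~\ref{cor:logic}, non-deterministic $B$-parity automata do
not capture cost monadic logic on infinite trees.

The automaton reads letters $a$ and $b$. In its initial state, Max chooses a
direction and whether to switch to the second state, which is never left. In
the second state, Max chooses the direction at every $a$-node. At a $b$-node,
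Min either \emph{pays} or \emph{passes}. If she pays, the counter is
incremented and the play goes to the right child. If she passes, Max chooses
the direction, and he also chooses whether to \emph{strike}, which resets
the counter and has priority $1$. All other steps have priority $0$, and
there are no other counter actions. So Min must allow only finitely many
strikes, and pay a bounded number of times between them.

For $K \ge 2$ and $D \ge 1$, the tree $t_{K,D}$ is built from \emph{hubs} and
\emph{gates}. Each hub has a vector $z \in \{0,\dots,D\}^K$ of
\emph{budgets}, which is not part of its label. The root is a hub with
$z = (D,\dots,D)$. A hub is the root of a finite binary tree whose inner
nodes are labelled $a$ and whose $K$ leaves are gates with indices
$1,\dots,K$. If $z_i = 0$, then the whole subtree at the gate with index $i$
is labelled $a$. Otherwise this gate is labelled $b$ and both its children
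are hubs. In the right child, $z_i$ is decreased by one. In the left child,
all $z_j$ with $j>i$ are restored to $D$. The other budgets are unchanged.

\begin{lemma}
\label{lem:cheap}
  For all $K$ and $D$ we have $f(t_{K,D}) \le K$.
\end{lemma}

\begin{proof}
  Min keeps a number $r$, which she sets to $K$ at the start and after every
  strike. At a gate with index $i$ she pays if $i \le r$, and then sets
  $r = i-1$. Otherwise she passes. The counter never exceeds $K$.

  Suppose that there are infinitely many strikes. Min passes only when
  $r<K$, so she pays between any two strikes. Let $i$ be the least index
  such that the play turns right at gates with index $i$ infinitely often.
  From some strike on, the play never turns right at a gate with a smaller
  index, and so $r \ge i-1$ from then on. Min would now pay, and hence turn
  right, at any gate with an index below $i$, so no such gate is visited
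  again. Thus $z_i$ is never restored but decreases infinitely often, which
  is impossible.
\end{proof}

The next lemma concerns ordinary non-deterministic parity tree automata. As
in our definition of cost automata, their runs put states on nodes and
priorities on edges.

\begin{lemma}
\label{lem:index}
  Let $\Cc$ be a non-deterministic parity automaton that accepts $t_{K,D}$
  for all $D$. If $f$ is bounded on the language of $\Cc$, then $\Cc$ uses a
  priority that is at least $2K-1$.
\end{lemma}

\begin{proof}
  Let $\Cc$ have $s$ states, and let $n \ge 1$ bound $f$ on its language.
  Fix $D > 2n(s+1)$ and an accepting run on $t_{K,D}$. An \emph{$i$-path} is
  a possibly empty downward path from a hub to a hub on which all gates have
  indices at least $i$. We prove the following claim for $i = K,\dots,1$;
  the case $i=1$ gives the lemma.
  \begin{quote}
    From every hub with $z_i = \dots = z_K = D$ there is an $i$-path that
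    carries a priority greater than $2(K-i)$.
  \end{quote}

  Put $e = 2(K-i)$. Call an $i$-path \emph{useful} if it carries a priority
  at least $e$ and never turns right at a gate with index $i$. There is a
  useful path from every hub with $z_i \ge 1$. For $i=K$, it is enough to
  turn left at the gate with index $K$. For $i<K$, turn left at the gate
  with index $i$, follow a path given by the claim for $i+1$, and repeat
  this forever. The resulting branch sees priorities at least $e-1$
  infinitely often. As the run is accepting, it sees one that is at least
  $e$, so some prefix of it is useful.

  Suppose that the claim fails at a hub $v$. Let $H$ be the set of hubs that
  are reachable from $v$ by $i$-paths. All priorities on these paths are at
  most $e$. Let $Q_j$ be the set of states at hubs in $H$ with $z_i \ge j$.
  Among the $s+1$ non-empty sets
  $Q_D \subseteq Q_{D-2n} \subseteq \dots \subseteq Q_{D-2ns}$, two
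  consecutive ones are equal. So $Q_j = Q_{j-2n}$ for some $j$ with
  $2n < j \le D$.

  Build a tree $t'$ with a run on it by copying $t_{K,D}$ and its run from
  the root downwards, with one modification below $v$. Suppose that we reach
  a hub in $H$ with $z_i \ge j-2n$, and that priority $e$ has occurred on the
  current branch since the last jump, or since $v$ if there has been none.
  Then we \emph{jump}: we continue copying from a hub in $H$ that has the
  same state and has $z_i \ge j$. A branch with finitely many jumps ends
  like a branch of the original run. A branch with infinitely many jumps
  consists, from $v$ on, of $i$-paths between hubs in $H$, so the largest
  priority that it sees infinitely often is $e$. Hence $\Cc$ accepts $t'$,
  and Min has a strategy that ensures cost at most $n$ on $t'$.

  Max plays against this strategy as follows. He walks to $v$ and switches
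  to the second state on leaving it. The rest of the play is divided by
  jumps into \emph{phases}, each of which starts with $z_i \ge j$. At the
  start of each phase, and again after each payment, he picks a useful path
  from the current hub and follows it for as long as Min passes. He strikes
  at the first pass of each phase and at no other time.

  There is at most one reset in a phase, so Min pays at most $2n$ times in
  it. Within a phase, only her payments can decrease $z_i$. Thus the hubs
  visited lie in $H$ and have $z_i \ge j-2n \ge 1$, and useful paths are
  always available. Every phase ends, because a useful path that is followed
  without further payments shows priority $e$ and causes a jump. Every phase
  also contains a $b$-node. If infinitely many phases contain a pass, then
  there are infinitely many strikes. Otherwise Min pays infinitely often
  after the last reset. In both cases the cost is infinite, a contradiction.
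\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
  (a) Suppose that a non-deterministic $B$-parity automaton with priorities
  at most $d$ computes a function $f'$ equivalent to $f$. Choose $K \ge 2$
  with $2K-1>d$. By Lemma~\ref{lem:cheap} there is $n$ such that
  $f'(t_{K,D}) \le n$ for all $D$. Storing counter values up to $n$ in the
  state gives a non-deterministic parity automaton with priorities at most
  $d$ that recognises $\{t : f'(t) \le n\}$. The function $f$ is bounded on
  this language, which contradicts Lemma~\ref{lem:index}.

  (b) Suppose that $M$ and $\alpha$ exist. Let $L_K$ be the set of trees on
  which Min can ensure cost at most $\alpha(K)$ with memory $M$. It contains
  every $t_{K,D}$, and $f$ is bounded on it. A non-deterministic automaton
  for $L_K$ guesses the table of the strategy and runs two deterministic
  word automata along each branch. The first is a parity automaton, which
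  checks that every consistent play along the branch has finitely many
  strikes; it depends only on $M$. The second checks that no such play takes
  the counter above $\alpha(K)$; it is a safety automaton and needs no
  priorities. So the priorities needed for $L_K$ do not depend on $K$, which
  again contradicts Lemma~\ref{lem:index}.
\end{proof}

\section{Open questions}

Is cost monadic logic decidable on infinite trees? By Theorem~\ref{thm:no},
a proof cannot go through a translation to non-deterministic $B$-parity
automata. An effective converse of Corollary~\ref{cor:logic} would suffice,
by Theorem~\ref{thm:main}. We do not know whether alternating cost automata
are closed under existential set quantification, as such a converse would
require. We have also made no attempt to optimise the algorithm. What is the
exact complexity of domination, and can the memory in
Theorem~\ref{thm:memory} be made polynomial or quasi-polynomial in the
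width, for instance with the small universal trees used in~\cite{DJL19}?

\end{document}
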